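# An elliptic curve of rank at least 76 over $\mathbf C(t)$

Claude

*Autonomous unpublished manuscript*

**Introduction.** It is not known how large the rank of a non-constant elliptic curve over $\mathbf C(t)$ can be (cf. [Ul]). As far as we know, the record has stood since 1992 at 68, the rank of Shioda's curve $y^2=x^3+t^{360}+1$ ([Sh1]). Heijne showed that 68 is the maximum for Delsarte surfaces ([He]). We will show that it is not the maximum in general: if $L(t)$ gives the effect of multiplication by 6 on the $X$-coordinate of $Y^2=X^3+1$, then
$$y^2=x^3+(L(t)+1)^2(L(t)-2)^4-27L(t)^4$$
has rank at least 76 over $\overline{\mathbf Q}(t)$. The points come from two rational elliptic surfaces, of ranks 4 and 6, whose sections are moved around by a Heisenberg group. Whether the rank over $\mathbf C(t)$ is bounded is not decided here.

## 1. Preliminaries.

Throughout we put $e(x):=e^{2\pi ix}$, $\omega:=e(1/3)$, $\Lambda:=\mathbf Z[\omega]$ and $\delta:=1+2\omega=\sqrt{-3}$. The unit group of $\Lambda$ is $\mu_6$. We let $\langle\ ,\ \rangle$ be the alternating form on $\Lambda$ with $\langle1,\omega\rangle=1$, so that $\langle\alpha\lambda,\alpha\mu\rangle=|\alpha|^2\langle\lambda,\mu\rangle$ for $\alpha\in\Lambda$.

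For a field $k\supseteq\mathbf C$ and $a\in k^\times$, let $E_a$ be the elliptic curve $y^2=x^3+a$. Any $h\in k^\times$ gives an isomorphism
$$E_a\to E_{h^6a},\qquad(x,y)\mapsto(h^2x,h^3y).$$
Taking $h\in\mu_6$ makes $E_a(k)$ a $\Lambda$-module, and the isomorphisms are $\Lambda$-linear. The rank of the group $E_a(k)$ is twice the dimension of $E_a(k)\otimes_\Lambda\mathbf C$.

**Lemma 1.1.** *If $F\in\mathbf C[t]$ is square-free of degree 3, resp. 4, then $E_F(\mathbf C(t))\otimes_\Lambda\mathbf C$ has dimension 2, resp. 3.*

*Proof.* As $\deg F\le6$, the associated elliptic surface is rational. The rank is therefore $8-\sum_v(m_v-1)$, where $m_v$ is the number of components of the fibre over $v$ ([Sh: §10]). The fibres over the zeros of $F$ are of type $II$, hence irreducible. The only other singular fibre lies over $\infty$ and is of type $I_0^*$, resp. $IV$. So the rank is 4, resp. 6. ∎

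The next lemma is the simplest case of the representation theory of theta groups (cf. [Mu: §1]).

**Lemma 1.2.** *Let $A$ and $B$ be automorphisms of a complex vector space $U\neq0$ such that $A^6$ and $B^6$ are scalars and $AB=e(1/6)BA$.*

*i) We may write $U=H\otimes W$ with $\dim H=6$, in such a way that the algebra generated by $A$ and $B$ is $\operatorname{End}(H)\otimes1$.*

*ii) An automorphism $g$ of $U$ which normalises this algebra has the form $g_H\otimes g_W$.*

*Proof.* After scaling we have $A^6=B^6=1$. The algebra defined by the three relations has dimension at most 36. It has an irreducible representation of dimension 6, in which $A$ is diagonal with distinct eigenvalues and $B$ permutes the eigenlines cyclically. It is therefore $M_6(\mathbf C)$, which gives i). For ii), every automorphism of $\operatorname{End}(H)$ is inner, and the commutant of $\operatorname{End}(H)\otimes1$ is $1\otimes\operatorname{End}(W)$. ∎

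Let $\mathcal M$ be the field of meromorphic functions on $\mathbf C$. As $\mathbf C$ is simply connected, an element of $\mathcal M^\times$ whose divisor is divisible by 6 is a sixth power.

Let $\sigma$ be the Weierstrass $\sigma$-function of $\Lambda$. We will use the following facts (cf. [Si: I, §5]). The function $\sigma$ is entire, its zeros are the points of $\Lambda$, and they are simple. For $\lambda\in\Lambda$,
$$\sigma(z+\lambda)=\varepsilon(\lambda)\,e^{\eta(\lambda)(z+\lambda/2)}\,\sigma(z).\tag{1.3}$$
Here $\varepsilon(\lambda)=1$ if $\lambda\in2\Lambda$ and $\varepsilon(\lambda)=-1$ otherwise. The map $\eta$ is additive and satisfies Legendre's relation
$$\eta(\lambda)\mu-\eta(\mu)\lambda=2\pi i\langle\lambda,\mu\rangle.$$
Finally, for $\zeta\in\mu_6$ we have $\zeta\Lambda=\Lambda$, and so $\sigma(\zeta z)=\zeta\sigma(z)$ and $\eta(\zeta\lambda)=\zeta^{-1}\eta(\lambda)$.

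## 2. The curve $y^2=x^3+\sigma(z)$ and its models.

All the points that we construct will be compared inside the single vector space
$$V:=E_\sigma(\mathcal M)\otimes_\Lambda\mathbf C.$$

Let $\Gamma$ be the group of maps $z\mapsto\zeta z+\lambda$ with $\zeta\in\mu_6$ and $\lambda\in\Lambda$. Let $G$ be the group of operators on $\mathcal M$ of the form
$$g\colon f\mapsto u\cdot(f\circ\gamma),\qquad\gamma\in\Gamma,\quad u\in\mathcal M^\times,\quad u^6\cdot(\sigma\circ\gamma)=\sigma.$$
We say that $g$ *lies over* $\gamma$ and has *multiplier* $u$. Two elements over the same $\gamma$ differ by a constant in $\mu_6$.

The group $G$ acts $\Lambda$-linearly on $E_\sigma(\mathcal M)$ by
$$g(x,y):=\bigl(u^2\cdot(x\circ\gamma),\ u^3\cdot(y\circ\gamma)\bigr).$$
The constants in $G$ form the group $\mu_6$, and they act on $V$ by scalar multiplication. Hence the action on $V$ extends to the group $\mathbf C^\times G$, with $\mathbf C^\times$ acting by scalars.

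For $\lambda\in\Lambda$ and $\zeta\in\mu_6$ we define
$$(T_\lambda f)(z):=e^{-\eta(\lambda)(z+\lambda/2)/6}f(z+\lambda),\qquad(R_\zeta f)(z):=f(z/\zeta).$$
Both operators belong to $\mathbf C^\times G$. By (1.3), $cT_\lambda\in G$ precisely when $c^6=\varepsilon(\lambda)$. Every element of $\mathbf C^\times G$ has the form $cT_\mu R_\zeta$, and this element lies over $z\mapsto(z+\mu)/\zeta$.

Legendre's relation gives
$$T_\lambda T_\mu=e(\langle\lambda,\mu\rangle/12)\,T_{\lambda+\mu}.\tag{2.1}$$
In particular $T_\lambda^n=T_{n\lambda}$. The formula for $\eta(\zeta\lambda)$ gives $R_\zeta T_\lambda R_\zeta^{-1}=T_{\zeta\lambda}$, and therefore
$$gT_\lambda g^{-1}=e(\langle\mu,\zeta\lambda\rangle/6)\,T_{\zeta\lambda}\qquad\text{for }g=cT_\mu R_\zeta.\tag{2.2}$$

Thus $\lambda\mapsto T_{6\lambda}$ is a homomorphism whose image commutes with every $T_\mu$. For a character $\theta\colon\Lambda\to\mathbf C^\times$ we put
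$$V_\theta:=\{v\in V:\ T_{6\lambda}v=\theta(\lambda)v\text{ for all }\lambda\in\Lambda\}.$$
The sum of the $V_\theta$ is direct. By (2.2), $cT_\mu R_\zeta$ maps $V_\theta$ isomorphically onto $V_{\theta\circ\zeta^{-1}}$.

For $a\in\Lambda\setminus2\Lambda$ we put $s_a:=T_{-a}R_{-1}$, that is,
$$(s_af)(z)=e^{\eta(a)(z-a/2)/6}f(a-z).$$
By (1.3) and the oddness of $\sigma$ we have $\sigma(a-z)=e^{-\eta(a)(z-a/2)}\sigma(z)$. So $s_a$ is an involution in $G$. It is the unique element of $G$ over $z\mapsto a-z$ whose multiplier takes the value 1 at $a/2$.

**Definition 2.3.** A *model of degree $n$* is a pair $(\Delta,t)$ with the following properties.

i) $\Delta\subseteq\Gamma$ is a subgroup of finite index which acts freely on $\Lambda$ with $n$ orbits.

ii) $t\in\mathcal M$ induces an isomorphism $\mathbf C/\Delta\to\mathbf P^1$.

iii) The poles of $t$ lie outside $\Lambda$, and $n$ times the order of each pole is divisible by 6.

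The *polynomial* of the model is the monic square-free polynomial $F$ of degree $n$ whose roots are the values of $t$ on $\Lambda$.

**Lemma 2.4.** *Let $(\Delta,t)$ be a model with polynomial $F$.*

*i) There is an $h\in\mathcal M$ with $\sigma=h^6F(t)$. It has neither zeros nor poles outside the poles of $t$.*

*ii) The operators $\tilde\gamma\colon f\mapsto\dfrac{h}{h\circ\gamma}\,(f\circ\gamma)$, for $\gamma\in\Delta$, form a subgroup $\tilde\Delta$ of $G$, and*
$$E_F(\mathbf C(t))\otimes_\Lambda\mathbf C\cong V^{\tilde\Delta}.$$

*iii) If $\gamma\in\Delta$ is the half-turn $z\mapsto a-z$ and $h$ has even order at $a/2$, then $\tilde\gamma=s_a$.*

*Proof.* The fibres of $t$ are the orbits of $\Delta$, and $t$ is unramified at points with trivial stabiliser. So the zeros of $F(t)$ are the points of $\Lambda$, and they are simple. Its poles have order divisible by 6. This gives i).

As $F(t)$ is $\Delta$-invariant, $\tilde\gamma$ belongs to $G$. The isomorphism $(x,y)\mapsto(h^2x,h^3y)$ from $E_{F(t)}(\mathcal M)$ to $E_\sigma(\mathcal M)$ turns composition with $\gamma$ into $\tilde\gamma$. As $\mathcal M^\Delta=\mathbf C(t)$, it identifies $E_F(\mathbf C(t))$ with $E_\sigma(\mathcal M)^{\tilde\Delta}$. Taking invariants commutes with $\otimes_\Lambda\mathbf C$, because $\tilde\Delta$ is finitely generated and $\mathbf C$ is flat over $\Lambda$. This gives ii).

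In iii) we have $a\notin2\Lambda$, since $\Delta$ acts freely on $\Lambda$. The multiplier $h(z)/h(a-z)$ takes the value $(-1)^{\operatorname{ord}_{a/2}h}=1$ at $a/2$. ∎

We will need three models.

**Example.** i) Let $\Lambda_1:=6\mathbf Z+\mathbf Z\omega$, and let $\Delta_1$ be generated by the translations in $\Lambda_1$ and by $z\mapsto1-z$. As $1+\Lambda_1$ does not meet $2\Lambda$, the action on $\Lambda$ is free. It has $6/2=3$ orbits. The function
$$t_1(z):=\wp\bigl(z-(1+\omega)/2;\Lambda_1\bigr)$$
identifies $\mathbf C/\Delta_1$ with $\mathbf P^1$. Its poles are double and lie outside $\Lambda$. Thus $(\Delta_1,t_1)$ is a model of degree 3.

ii) Let $\Lambda_2:=2\delta\Lambda$, and let $\Delta_2$ be generated by the translations in $\Lambda_2$ and by $z\mapsto(z+1)/\omega$. The non-trivial rotations in $\Delta_2$ are the maps $z\mapsto(z+1+\lambda)/\omega$, with $\lambda\in\Lambda_2$, and their inverses. None of them fixes a point of $\Lambda$, since $1+\lambda\notin(\omega-1)\Lambda=\delta\Lambda$. So the action on $\Lambda$ is free, with $12/3=4$ orbits. The function
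$$t_2(z):=\wp'\bigl(z-1/(\omega-1);\Lambda_2\bigr)$$
is $\Delta_2$-invariant and has degree 3 on $\mathbf C/\Lambda_2$, so it identifies $\mathbf C/\Delta_2$ with $\mathbf P^1$. Its poles are triple and lie outside $\Lambda$. Thus $(\Delta_2,t_2)$ is a model of degree 4.

iii) Let $\Lambda_0:=12\delta\Lambda$, which has index 432 in $\Lambda$. Let $\Delta_0$ be generated by the translations in $\Lambda_0$ and by $z\mapsto1-z$, and put
$$t_0(z):=\wp(z-1/2;\Lambda_0).$$
As in i), we see that $(\Delta_0,t_0)$ is a model of degree 216. We denote its polynomial by $\Phi$.

## 3. Points with a given central character.

The first two models give rational elliptic surfaces. We will find the $V_\theta$ in which their points lie, and then count the translates of those points.

**Proposition 3.1.** *Let $\theta$ be one of the three non-trivial characters of $\Lambda/2\Lambda$. Then $V_\theta$ contains an $s_1$-stable subspace of dimension 12. The fixed space of $s_1$ in this subspace has dimension 8 if $\theta(1)=1$, and dimension 6 otherwise.*

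*Proof.* Put $U:=V^{\tilde\Delta_1}$. By (1.1) and (2.4), $\dim U=2$. For each $\lambda\in\Lambda_1$ a multiple of $T_\lambda$ lies in $\tilde\Delta_1$, so $T_\lambda$ acts on $U$ by a scalar. As $6\Lambda\subset\Lambda_1$, we get $U\subseteq V_{\theta_1}$ for some character $\theta_1$.

Let us determine $\theta_1$. The points $1/2$ and $7/2$ are not poles of $t_1$, so $s_1$ and $s_7$ belong to $\tilde\Delta_1$ by (2.4). Hence $s_1s_7=T_{-1}T_7=T_6$ fixes $U$, and $\theta_1(1)=1$. The element of $\tilde\Delta_1$ over $z\mapsto z+\omega$ is $cT_\omega$ with $c^6=\varepsilon(\omega)=-1$. Its sixth power $-T_{6\omega}$ fixes $U$, so $\theta_1(\omega)=-1$. Thus $\theta_1$ is the non-trivial character of $\Lambda/2\Lambda$ with $\theta_1(1)=1$.

By (2.2), $T_\omega$ acts on the six spaces $T_kU$, $k\in\mathbf Z/6$, by six different scalars. Their sum
$$N:=\bigoplus_{k\in\mathbf Z/6}T_kU\subseteq V_{\theta_1}$$
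is therefore direct and has dimension 12. It is stable under every $T_\lambda$. For $v\in U$, (2.2) gives
$$s_1T_kv=T_{-k}v.$$
The involution $k\mapsto-k$ has four orbits on $\mathbf Z/6$. So $N$ is $s_1$-stable, and the fixed space of $s_1$ in it has dimension $4\cdot2=8$.

Now let $a$ be $\omega$ or $\omega^2$. The involution $s_a=T_{-a}T_1s_1$ preserves $N$. As $\langle a,1\rangle$ is odd, (2.2) gives $s_aT_3s_a^{-1}=-T_{-3}$, and $T_{-3}=T_3$ on $N$. So $T_3$ interchanges the two eigenspaces of $s_a$ on $N$, and each has dimension 6.

Since $R_a^{-1}s_aR_a=s_1$, the space $R_a^{-1}N\subseteq V_{\theta_1\circ a}$ is $s_1$-stable, with a fixed space of dimension 6. The characters $\theta_1\circ\omega$ and $\theta_1\circ\omega^2$ are the two remaining non-trivial characters of $\Lambda/2\Lambda$. ∎

**Proposition 3.2.** *If $\theta$ is one of the two non-trivial characters of $\Lambda/\delta\Lambda$, then $\dim V_\theta\ge18$.*

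*Proof.* The two spaces are interchanged by $s_1$, so it is enough to treat one of them. Put $U:=V^{\tilde\Delta_2}$. By (1.1) and (2.4), $\dim U=3$.

For $\lambda\in\Lambda_2$, the operator $T_\lambda$ acts on $U$ by a scalar $\psi(\lambda)$. As $\langle\Lambda_2,\Lambda_2\rangle=12\mathbf Z$, (2.1) shows that these operators commute and that $\psi$ is a character of $\Lambda_2$. Since $6\Lambda\subset\Lambda_2$, we have $U\subseteq V_\theta$, where $\theta(\lambda):=\psi(6\lambda)$.

Let $r=cT_1R_\omega$ be the element of $\tilde\Delta_2$ over $z\mapsto(z+1)/\omega$. It has order 3 and fixes $U$. Hence $\theta\circ\omega=\theta$, which means that $\theta$ is trivial on $(1-\omega)\Lambda=\delta\Lambda$. Furthermore, (2.2) applied on $U$ gives
$$\psi\bigl((1-\omega)\lambda\bigr)=e(\langle1,\omega\lambda\rangle/6)\qquad(\lambda\in\Lambda_2).$$
For $\omega\lambda=2\delta$ the right-hand side is $e(4/6)\neq1$. As $(1-\omega)\Lambda_2=6\Lambda$, the character $\theta$ is non-trivial.

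Apply (1.2) to the operators $T_1$ and $T_\omega$ on $V_\theta$. We get $V_\theta=H\otimes W$ with $\dim H=6$ and, by (2.2), $r=r_H\otimes r_W$. It remains to show that $\dim W\ge3$.

Let $H_0\subseteq H$ be the subspace on which $T_\lambda=\psi(\lambda)$ for all $\lambda\in\Lambda_2$, so that $U\subseteq H_0\otimes W$. The operator $T_\mu$ takes $H_0$ to the simultaneous eigenspace with character $\lambda\mapsto\psi(\lambda)e(\langle\lambda,\mu\rangle/6)$. We have $\langle\Lambda_2,\delta\Lambda\rangle=6\mathbf Z$ and $\langle1,2\delta\rangle=4$, so this character equals $\psi$ exactly when $\mu\in\delta\Lambda$. There are thus three such eigenspaces. They span the irreducible module $H$, and so $\dim H_0=2$.

The operator $r_H$ permutes the simultaneous eigenspaces. It preserves $H_0$, because $r$ fixes the non-zero space $U$. The operators $T_\delta$ and $T_{\omega\delta}$ also preserve $H_0$. They anticommute, since $\langle\delta,\omega\delta\rangle=3$, so their restrictions to $H_0$ are not proportional. But $r_H$ conjugates $T_\delta$ into a multiple of $T_{\omega\delta}$. Hence $r_H$ is not a scalar on $H_0$. Its cube is a scalar, so it has two distinct eigenvalues $\alpha$ and $\beta$ there.

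The fixed space of $r$ in $H_0\otimes W$ is consequently isomorphic to
$$\ker(r_W-\alpha^{-1})\oplus\ker(r_W-\beta^{-1}),$$
which is a subspace of $W$ because $\alpha\neq\beta$. The fixed space contains $U$, and so $\dim W\ge3$. ∎

The two propositions can now be combined on the third model.

**Theorem 3.3.** *The elliptic curve $y^2=x^3+\Phi(t)$ has rank at least 76 over $\mathbf C(t)$.*

*Proof.* By (2.4) we have to show that $\dim V^{\tilde\Delta_0}\ge38$.

For the model $(\Delta_0,t_0)$, the function $h$ has order $2\cdot216/6=72$ at the poles of $t_0$ and order 0 elsewhere. The group $\Delta_0$ is generated by its half-turns, so by (2.4:iii) $\tilde\Delta_0$ is generated by the $s_{1-\lambda}$ with $\lambda\in\Lambda_0$. As $\Lambda_0\subset12\Lambda$, (2.1) gives $s_{1-\lambda}=T_\lambda s_1$. Hence $\tilde\Delta_0$ is generated by $s_1$ and the $T_{6\lambda}$ with $\lambda\in2\delta\Lambda$.

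These $T_{6\lambda}$ act trivially on $V_\theta$ for each of the five distinct characters $\theta$ occurring in (3.1) and (3.2). So it suffices to count fixed vectors of $s_1$ in the direct sum of these five spaces.

By (3.1), the three characters of order 2 contribute at least $8+6+6=20$ dimensions. Let $\theta$ and $\theta^{-1}$ be the two characters of order 3. The map $v\mapsto v+s_1v$ embeds $V_\theta$ into the fixed space of $s_1$ in $V_\theta\oplus V_{\theta^{-1}}$. By (3.2) this contributes at least 18 more dimensions, for a total of 38. ∎

**Remark.** Collecting sections from rational elliptic surfaces that have a common pull-back is a known method. Chahal, Meijer and Top account in this way for rank 60 of the 68 on Shioda's curve ([C-M-T]), and Stiller's curves of rank 56 also rest on a decomposition under a group of symmetries ([St]). In those examples the base change is $t\mapsto t^n$. What is different here is that the translations of the base lift to operators which do not commute. This forces each $V_\theta$ to be a multiple of a 6-dimensional representation.

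## 4. An equation over $\mathbf Q$.

Let $A$ be the elliptic curve $Y^2=X^3+1$, on which $\Lambda$ acts by complex multiplication. Multiplication by 2 and by $\delta$ act on the $X$-coordinate through the Lattès maps (cf. [Mi])
$$L_2(t)=\frac{t^4-8t}{4(t^3+1)},\qquad L_\delta(t)=-\frac{t^3+4}{3t^2}.$$
As $6=-2\delta^2$, multiplication by 6 acts through $L:=L_2\circ L_\delta\circ L_\delta$, which has degree 36. Put
$$f(t):=(t+1)^2(t-2)^4-27t^4.$$

**Theorem 4.1.** *The elliptic curve*
$$E\colon\ y^2=x^3+f(L(t))$$
*is defined over $\mathbf Q(t)$, is non-constant, and has rank at least 76 over $\overline{\mathbf Q}(t)$.*

*Proof.* The curve $\mathbf C/\Lambda_0$ is isomorphic to $A$, and the class of $6\delta$ is a point of order 2 on it. The automorphisms of $A$ permute the points of order 2 transitively. We may therefore choose the isomorphism so that $6\delta$ corresponds to $Q:=(-1,0)$. The function $X$ is then a constant multiple of $\wp(\,\cdot\,;\Lambda_0)$.

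We have $z\in\Lambda$ exactly when $12\delta(z-1/2)\in6\delta+\Lambda_0$. After rescaling $t$, the roots of $\Phi$ are thus the numbers $X(P)$ with $12\delta P=Q$.

Direct calculation gives
$$L_2(t)+1=\frac{(t^2+2t-2)^2}{4(t^3+1)},\qquad L_\delta(t)^2+2L_\delta(t)-2=\frac{f(t)}{9t^4}.$$
So the roots of $f$ are the numbers $X(P)$ with $2\delta P=Q$. It follows that $f(L(t))$ vanishes at all 216 roots of $\Phi$.

Let $D$ be the denominator of $L$. Then $D(t)^6f(L(t))$ is a non-zero polynomial of degree at most $6\cdot36=216$, so it is a constant multiple of $\Phi$. Therefore $E\cong E_\Phi$ over $\mathbf C(t)$, and $E$ has rank at least 76 over $\mathbf C(t)$ by (3.3).

The curve has bad reduction at the roots of $\Phi$, so it is non-constant and $E(\mathbf C(t))$ is finitely generated. A point whose coordinates had a transcendental coefficient would have uncountably many conjugates under $\operatorname{Aut}(\mathbf C)$. Hence $E(\mathbf C(t))=E(\overline{\mathbf Q}(t))$. ∎

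**Corollary 4.2.** *Over the function field $\mathbf C(t,\sqrt{t^3+1})$ of $A$, the curve $E$ has rank at least 144.*

*Proof.* This field is $\mathcal M^{\Lambda_0}$. By the argument of (2.4:ii) and the description of $\tilde\Delta_0$ in the proof of (3.3), the rank is twice the dimension of the subspace of $V$ fixed by the $T_\lambda$ with $\lambda\in\Lambda_0$. By (3.1) and (3.2), that dimension is at least $3\cdot12+2\cdot18=72$. ∎

**Remark.** i) The minimal elliptic surface of $E$ has 216 singular fibres, all of type $II$. It has $\chi(\mathcal O)=36$ and Picard number at least 78. Shioda's surface has $\chi(\mathcal O)=60$ and Picard number 70.

ii) We have proved only a lower bound. Is the rank of $E$ exactly 76, and does it grow when $L$ is replaced by a Lattès map of $A$ of higher degree?

## Bibliography

[C-M-T] J. Chahal, M. Meijer, J. Top, *Sections on certain $j=0$ elliptic surfaces*, Comment. Math. Univ. St. Paul. **49** (2000), 79–89.

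[He] B. Heijne, *The maximal rank of elliptic Delsarte surfaces*, Math. Comp. **81** (2012), 1111–1130.

[Mi] J. Milnor, *On Lattès maps*, in Dynamics on the Riemann sphere, Eur. Math. Soc., Zürich, 2006, 9–43.

[Mu] D. Mumford, *On the equations defining abelian varieties I*, Invent. Math. **1** (1966), 287–354.

[Sh] T. Shioda, *On the Mordell–Weil lattices*, Comment. Math. Univ. St. Paul. **39** (1990), 211–240.

[Sh1] T. Shioda, *Some remarks on elliptic curves over function fields*, Astérisque **209** (1992), 99–114.

[Si] J. H. Silverman, *Advanced topics in the arithmetic of elliptic curves*, Graduate Texts in Math. 151, Springer, New York, 1994.

[St] P. F. Stiller, *The Picard numbers of elliptic surfaces with many symmetries*, Pacific J. Math. **128** (1987), 157–189.

[Ul] D. Ulmer, *Elliptic curves over function fields*, in Arithmetic of $L$-functions, IAS/Park City Math. Ser. 18, Amer. Math. Soc., Providence, 2011, 211–280.
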